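\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\minmorse}{\textsc{Min-Morse Matching}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}

\title{Non-collapsible subdivisions of a simplex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

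\begin{abstract}
We study the number of critical simplices of optimal Morse matchings on linear triangulations of convex sets. We first show that for every $d\ge 15$ the $d$-simplex has a linear subdivision that is not collapsible. This disproves Lickorish's conjecture and Goodrick's conjecture. It also gives a negative answer to Hudson's question whether subdivision preserves collapsibility.

Our second result shows that the failure has the largest possible order. Every simplicial complex of dimension $d\ge15$ has arbitrarily large linear subdivisions on which every discrete gradient leaves a constant fraction of all simplices critical. Finally, the same construction yields complete simplicial fans that are not shellable.
\end{abstract}

\section{Introduction}

A smooth convex body carries a Morse function with a single critical point, namely the squared distance from an interior point. In Forman's discrete Morse theory~\cite{Forman}, a Morse function is replaced by a discrete gradient, or Morse matching, which pairs simplices with their cofacets in an acyclic way~\cite{Chari}. The unpaired simplices are called critical. A complex has a gradient with a single critical simplex exactly when it is collapsible. It is therefore natural to expect every linear triangulation of a convex set to be collapsible.

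The question also matters for computation. Gradients with few critical simplices are used to shrink a complex before its homology is computed, and finding the best one is the problem \minmorse. Bauer and Rathod~\cite{BR19,BR25} proved that this problem is very hard to approximate in the worst case. They also pointed out that structured and random instances tend to have excellent gradients, and they gave an explanation for random ones. For geometric instances the oldest candidate explanation is convexity. That convexity suffices is a conjecture of Lickorish, which goes back to the piecewise linear topology of the 1960s.

In this paper we show that the conjecture is false. In high dimensions, a linear triangulation of a simplex can be as far from collapsible as any complex can be, up to a constant factor.

\subsection{Related work}

Joswig and Pfetsch~\cite{JP} proved that optimal Morse matchings are NP-hard to compute, and Tancer~\cite{Tancer} proved that recognizing collapsible $3$-complexes is NP-complete. Inapproximability and parameterized hardness were established in~\cite{BR19,BR25}. Philip and V{\aa}gset~\cite{PV} studied the dependence on treewidth. These results concern general complexes and make no convexity assumption.

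For convex complexes, Rudin~\cite{Rudin} found a subdivision of the tetrahedron that is not shellable. Chillingworth~\cite{Chill} proved that every linear triangulation of a convex polytope of dimension at most $3$ is nevertheless collapsible. The strongest result in higher dimensions that we know of is due to Adiprasito and Benedetti~\cite{AB}: every subdivision of a convex polytope becomes collapsible after one barycentric subdivision. We are not aware of an earlier non-collapsible convex complex in any dimension.

Non-collapsible balls without a convex realization have been known since the work of Bing~\cite{Bing}, Goodrick~\cite{Goodrick}, and Lickorish and Martin~\cite{LM}. They contain a complicated knot with few edges. Benedetti~\cite{Benedetti} developed the underlying principle in all dimensions: a good gradient bounds the topology of the complement of a subcomplex by the number of faces of that subcomplex. We use this principle in the form of a Morse inequality with local coefficients~\cite{Skoldberg,CGN}. The new task is to violate it with straight simplices.

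Several other ingredients are borrowed. We use Fox colorings~\cite{Fox} and a polytopal version of Artin's spinning~\cite{Artin}. Our building block resembles the swirls in Viglietta's spherical diagrams~\cite{Viglietta}. Gluing many gadgets along distinguished edges is the mechanism of the reductions in~\cite{BR19,BR25}, and placing many almost disjoint cells on few points is in the spirit of K\'arolyi and Solymosi~\cite{KS}.

\subsection{The collapsibility problems}

All subdivisions in this paper are linear. The following three problems are discussed in~\cite{AB}. The first two appear in Kirby's list~\cite[Problem~5.5]{Kirby}, and the third in Hudson's book~\cite{Hudson}.
\begin{description}
\item[Lickorish's conjecture.] Every subdivision of a simplex is collapsible.
\item[Goodrick's conjecture.] Every linear triangulation of a star-shaped ball in $\R^d$ is collapsible.
\item[Hudson's problem.] Is every subdivision of a collapsible complex collapsible?
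\end{description}
A simplex is star-shaped and collapsible, so a counterexample to the first statement settles all three.

\subsection{Our contributions}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
Subdivisions of the $d$-simplex & Optimum of \minmorse & Reference\\
\hline\hline
$d\le3$ & always $1$ & \cite{Chill}\\
\hline
any $d$, after a barycentric subdivision & always $1$ & \cite{AB}\\
\hline
$d\ge15$, with $N$ simplices & can be $\Omega(N)$ & this paper\\
\hline
\end{tabular}
\caption{Optimal Morse matchings on subdivisions of a simplex.}
\end{table}

In Section~\ref{sec:results} we prove the following for every $d\ge15$.
\begin{itemize}
\item The $d$-simplex has a subdivision that is not collapsible (Theorem~\ref{thm:main}). In particular, the barycentric subdivision in the theorem of~\cite{AB} cannot be omitted.
\item There is a constant $c_d>0$ such that every $d$-dimensional complex has arbitrarily large subdivisions on which every gradient has at least $c_dN$ critical triangles. Here $N$ is the total number of simplices (Theorem~\ref{thm:linear}).
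\item There is a complete simplicial fan in $\R^d$ that is not shellable (Corollary~\ref{cor:fan}).
\end{itemize}

The proof is a counting argument. In Section~\ref{sec:gadget} we construct a gadget, which is a complex of codimension two in $\R^d$. Its complement carries a nonzero twisted cohomology class of degree two. A gradient has to pay for each such class with a critical triangle or with an edge of the gadget, and each edge can pay only once. The gadget can be flattened so that it is thin at all of its edges simultaneously. In Section~\ref{sec:packing} we use this to place many copies that share edges so heavily that there are more copies than edges. Every triangulation containing these copies then forces critical triangles.

\section{Topological preliminaries}

\subsection{Simplicial complexes}

Complexes are finite and geometric. We write $|K|$ for the underlying space of $K$ and $f_k(K)$ for its number of $k$-simplices. A complex $K'$ is a \emph{subdivision} of $K$ if $|K'|=|K|$ and every simplex of $K'$ lies in a simplex of $K$. Every polytopal complex has a triangulation without new vertices, obtained by pulling the vertices in a fixed order. Throughout, $\F$ is the field with seven elements.

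\subsection{Discrete Morse theory and twisted cochains}

A \emph{discrete Morse function} on $K$ is a real function $f$ on the simplices that is weakly increasing under inclusion, and whose level sets are single simplices or pairs $\{\sigma,\eta\}$ with $\sigma$ a facet of $\eta$. The pairs form the \emph{gradient} $\cV$ of $f$, and the other simplices are \emph{critical}. Let $m_k(\cV)$ be the number of critical $k$-simplices. A complex is \emph{collapsible} if and only if it has a gradient whose only critical simplex is a vertex.

Let $L$ be a subcomplex of $K$. Let $\cL$ be a locally constant sheaf of one-dimensional $\F$-vector spaces on $|K|\setminus|L|$. If $\sigma\notin L$, the open star of $\sigma$ is contractible and disjoint from $|L|$. Let $\cL_\sigma$ be the space of sections over this star. Such a section is determined by its value at any point of the open simplex. For $\sigma\subset\eta$, restriction gives an isomorphism $\cL_\sigma\to\cL_\eta$. Put
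\[
C^k(K,L;\cL)=\bigoplus_{\sigma\notin L,\ \dim\sigma=k}\cL_\sigma .
\]
The coboundary $\delta$ is the usual alternating sum over facets, with the facets in $L$ left out. The simplices outside $L$ are closed under taking cofaces, so $\delta\delta=0$. We write $H^k(K,L;\cL)$ for the cohomology.

\begin{lemma}\label{lem:morse}
Every gradient $\cV$ on $K$ satisfies $\dim H^k(K,L;\cL)\le m_k(\cV)+f_{k-1}(L)$.
\end{lemma}

\begin{proof}
Let $\cV$ be the gradient of $f$. Divide the $k$-simplices outside $L$ into three sets. The set $S_-$ contains those paired with a facet outside $L$, the set $S_+$ those paired with a cofacet, and $S_0$ the rest. A simplex in $S_0$ is critical or is paired with a facet in $L$. Hence $|S_0|\le m_k(\cV)+f_{k-1}(L)$.

Every class has a representative that vanishes on $S_-$. To find one, go through the pairs $(\rho,\sigma)$ with $\sigma\in S_-$ in increasing order of $f$. For each pair, add the coboundary of a cochain supported on $\rho$ so that the value at $\sigma$ becomes zero. This only changes values at cofacets of $\rho$, and all of these except $\sigma$ have larger $f$.

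Next, suppose that a nonzero cocycle $\omega$ vanishes on $S_-\cup S_0$. Choose $\sigma$ in its support with $f(\sigma)$ least. Then $\sigma$ is paired with a cofacet $\eta\notin L$, whose other facets have smaller $f$. So $\delta\omega(\eta)=\pm\omega(\sigma)\neq0$, a contradiction. Thus the cocycles vanishing on $S_-$ are determined by their values on $S_0$, and they represent all classes.
\end{proof}

\subsection{Local systems from walls}\label{sec:walls}

Let $W\subset\R^d$ be open and let $\Omega$ be a finite union of $(d-1)$-polytopes, subdivided into polytopal strata. Label each $(d-1)$-dimensional stratum with an involution of $\F$. Suppose that the labels met by a small loop around any $(d-2)$-dimensional stratum in $W$ compose to the identity. Then there is a locally constant sheaf on $W$ with fiber $\F$ that is constant on $W\setminus\Omega$, and whose sections are transformed by the label when they cross a stratum. Strata of higher codimension impose no condition.

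In particular, consider a finite family of $(d-1)$-polytopes, called \emph{walls}, whose total boundary modulo $2$ is contained in a closed set $Z$. Letting each wall act by $a\mapsto-a$ gives a locally constant sheaf of one-dimensional vector spaces on $\R^d\setminus Z$. We call it the \emph{sign system} of the walls.

\section{Geometric preliminaries}

We need to extend a complex to a triangulation without subdividing it. This follows from the completion theorem for fans.

\begin{theorem}[Ewald and Ishida~\cite{EI}, Rohrer~\cite{Rohrer}]\label{thm:completion}
Every finite simplicial fan in a finite-dimensional real vector space is a subfan of a finite complete simplicial fan.
\end{theorem}

\begin{lemma}\label{lem:extend}
Let $L$ be a simplicial complex in the interior of a $d$-simplex $\Delta\subset\R^d$. Then $\Delta$ has a subdivision that contains $L$ and $\partial\Delta$ as subcomplexes.
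\end{lemma}

\begin{proof}
Place $\Delta$ at height $1$ in $\R^{d+1}$, and complete the fan spanned by $L\cup\partial\Delta$. The boundary of the cone over $\Delta$ is a union of cones of the complete fan. So the relative interior of any other cone lies entirely inside or entirely outside the cone over $\Delta$. The cones contained in the cone over $\Delta$ cut out the required subdivision.
\end{proof}

We also need a standard error bound.

\begin{lemma}\label{lem:hoffman}
Let $X$ be a finite union of polytopes and $\lambda$ an affine map. Suppose that $X\cap\lambda^{-1}(0)$ is contained in a segment $e$. Then there is a constant $C$ such that $\dist(a,e)\le C|\lambda(a)|$ for all $a\in X$.
\end{lemma}

\begin{proof}
It suffices to treat a single polytope. If it misses $\lambda^{-1}(0)$, use compactness. Otherwise, Hoffman's theorem~\cite{Hoffman} bounds the distance from a point $a$ of the polytope to its intersection with $\lambda^{-1}(0)$ by a constant times $|\lambda(a)|$.
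\end{proof}

\section{Construction of the gadget}\label{sec:gadget}

Fix $d\ge15$. We first describe a configuration of triangles in $\R^3$, and then spin it into $\R^d$.

\subsection{The building block for the gadget}

Let $G$ be the group of order $12$ generated by
\[
\alpha(x_1,x_2,x_3)=(x_3,x_1,x_2),\qquad \beta(x_1,x_2,x_3)=(-x_1,-x_2,x_3).
\]
It consists of the cyclic permutations of the coordinates, combined with an even number of sign changes. The \emph{tips} are the twelve points in the orbit of $(2,3,1)$. They lie on a sphere centered at the origin. Four of them get names:
\[
p=(2,3,1),\qquad p'=(-2,-3,1),\qquad q=(1,2,3),\qquad q'=(-1,-2,3).
\]
A \emph{spoke} is a segment from the origin to a tip.

The \emph{blades} are the six images under $G$ of the triangle $\conv\{0,p,p'\}$. With parameters $|u|\le w\le1$, they are
\[
\begin{array}{lll}
\text{type 1:}& (w,2u,3u), & (-w,2u,-3u),\\
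\text{type 2:}& (3u,w,2u), & (-3u,-w,2u),\\
\text{type 3:}& (2u,3u,w), & (2u,-3u,-w).
\end{array}
\]
The \emph{position} of a nonzero point of a blade is $|u|/w\in[0,1]$. The points of position $1$ form the two spokes of the blade.

The \emph{shields} are the six images under $G$ of the tetrahedron $\Theta=\conv\{p,p',q,q'\}$. For each shield, choose one $\gamma\in G$ that maps $\Theta$ to it. The triangles
\[
\gamma\conv\{p,p',q\}\qquad\text{and}\qquad\gamma\conv\{p',q,q'\}
\]
are the \emph{caps} of the shield. The images under $\gamma$ of $[p,q]$, $[q,q']$ and $[q',p']$ are its \emph{rim edges}, and they do not depend on the choice of $\gamma$. Modulo $2$, the boundary of the blade $\gamma\conv\{0,p,p'\}$ together with these two caps consists of two spokes and three rim edges.

Finally, the \emph{probe} is the triangle $\conv\{0,p,q\}$. Its edges are two spokes and a rim edge.

Blades, caps, the probe and their faces are called \emph{base simplices}. The \emph{height} $h_\sigma$ on a base simplex $\sigma$ is the affine function that is $0$ at the origin and $1$ at the tips. On a blade it equals $w$, and on a cap it equals $1$.

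\begin{lemma}\label{lem:base}
The building block has the following properties.
\begin{enumerate}
\item[(i)] Two blades of the same type meet only at the origin. A blade of type $i$ and a blade of type $i+1 \pmod 3$ cross transversally in a segment that starts at the origin. We call the first blade the \emph{host} and the second the \emph{guest}. The segment has position $2/9$ on the host and position $3/4$ on the guest. Along it, the height on the host is $9/4$ times the height on the guest. Each of the two rays of position $3/4$ in a blade contains such a segment.
\item[(ii)] The interior of the probe meets exactly one blade. This blade has type $2$, and the probe crosses it transversally at position $5/23$. There the height on the blade is $23/8$ times the height on the probe.
\item[(iii)] Two distinct shields are disjoint or meet in a common vertex.
\item[(iv)] Every rim edge is an edge of the convex hull of the tips.
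\item[(v)] For every tip $t$, the line $\R t$ meets each base simplex exactly in the face spanned by those of its vertices that belong to $\{0,t\}$.
\end{enumerate}
\end{lemma}

The proof is a short computation and is given in Appendix~\ref{app:base}.

\subsection{Construction of the complex $L$}

Write $\R^d=\R^3\times\R^{d-3}$. Let $Q\subset\R^{d-3}$ be a full-dimensional simplex whose vertices $k_0,\dots,k_{d-3}$ sum to zero. For a base simplex $\sigma$ and a nonempty face $F$ of $Q$, put
\[
\sigma\otimes F=\{(x,y): x\in\sigma,\ y\in h_\sigma(x)F\}.
\]
If the origin is not a vertex of $\sigma$, this is the product $\sigma\times F$. Otherwise it is the pyramid with apex $o=(0,0)$ over $\sigma_1\times F$, where $\sigma_1$ is the face of $\sigma$ spanned by its tips. In both cases it is a convex polytope. Its vertices are among $o$ and the points $(t,k_i)$, where $t$ is a tip.

The gadget has the following parts.
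\begin{itemize}
\item The \emph{walls} are the $(d-1)$-polytopes $\sigma\otimes Q$, where $\sigma$ is a blade or a cap.
\item The \emph{frame} consists of the cells $\sigma\otimes F$, where $\sigma$ is a blade or a cap and $F$ is a facet of $Q$, the cells $e\otimes Q$, where $e$ is a spoke or a rim edge, and all their faces.
\item The \emph{test triangle} is $\tau=\conv\{0,p,q\}\otimes\{k_0\}$.
\item The \emph{body} $X$ is the union of the walls and $\tau$. It contains the frame.
\end{itemize}
The boundary of a wall $\sigma\otimes Q$ is $\sigma\otimes\partial Q+\partial\sigma\otimes Q$. So the total boundary of the walls modulo $2$ is contained in the frame. The three edges of $\tau$ belong to the frame. Walls do cross each other, but we now check that cells of the frame do not.

\begin{lemma}\label{lem:complex}
The frame together with $\tau$ is a polytopal complex.
\end{lemma}

\begin{proof}
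Let $\sigma,\sigma'$ be base simplices and let $x\in\sigma\cap\sigma'$. We claim that $x$ lies in the face spanned by their common vertices in each of two cases:
\begin{enumerate}
\item[(a)] $\sigma$ is a face of a spoke or of a rim edge;
\item[(b)] $h_\sigma(x)=h_{\sigma'}(x)$.
\end{enumerate}
Case (a) follows from Lemma~\ref{lem:base}(iv) and~(v). In case (b) we may assume that $\sigma$ and $\sigma'$ are distinct triangles. If the common height is $0$, then $x=0$ is a common vertex. If it is $1$, then $x$ lies in the faces of $\sigma$ and $\sigma'$ spanned by tips. These are faces of caps, and the caps form a simplicial complex by~(iii). If the height is strictly between $0$ and $1$, then each triangle is a blade or the probe. By (i) and~(ii), equal heights are only possible when $x$ lies on a spoke of the probe. Then (v) shows that this spoke is a common edge. This proves the claim.

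Now let $(x,y)$ lie in two of our cells $\sigma\otimes F$ and $\sigma'\otimes F'$. If $F=Q$ or $F'=Q$, then case (a) applies. Otherwise $y$ lies in both $h_\sigma(x)\partial Q$ and $h_{\sigma'}(x)\partial Q$, so case (b) applies. Let $\sigma''$ be the face spanned by the common vertices of $\sigma$ and $\sigma'$. The two cells meet in $\sigma''\otimes(F\cap F')$ if $F\cap F'$ is nonempty, and in $\{o\}$ or the empty set otherwise. This is a common face.
\end{proof}

Let $L$ be a triangulation of the frame without new vertices. Then $L\cup\{\tau\}$ is a simplicial complex and $\tau\notin L$. Let $E_0$ be the number of edges of $L$.

\subsection{Thinness of the edges}

Translate the points $(i,i^2,i^3,i^4)$, $0\le i\le d-3$, so that they sum to zero. Let $\pi_0:\R^{d-3}\to\R^4$ be the linear map that sends $k_i$ to the $i$-th of them. Put
\[
\pi:\R^d\to\R^7,\qquad \pi(x,y)=(x,\pi_0y).
\]
For any indices $i,j$, possibly equal, the polynomial $(s-i)^2(s-j)^2$ gives an affine function on $\R^4$ that vanishes at $\pi_0k_i$ and $\pi_0k_j$ and is positive at the other points. Its value at the origin is the mean of its values at the points, and so is positive. After normalizing, we obtain a linear function $\psi_{ij}$ such that
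\begin{equation}\label{eq:psi}
\psi_{ij}(\pi_0y)\le1\ \text{ on }Q,\qquad\text{with equality exactly on }[k_i,k_j].
\end{equation}
The map $\pi$ sends distinct vertices of $L$ to distinct points. For an edge $e$ of $L$, let $\ell_e\subset\R^7$ be the line through $\pi(e)$.

\begin{lemma}\label{lem:thin}
For every edge $e$ of $L$ we have $X\cap\pi^{-1}(\ell_e)=e$.
\end{lemma}

\begin{proof}
Clearly $e$ is contained in the left side. Let $(x,y)\in X$ satisfy $\pi(x,y)\in\ell_e$.

Suppose first that $e$ joins $(t,k_i)$ and $(t',k_j)$. Then $\psi_{ij}(\pi_0y)=1$. Since $y\in Q$, \eqref{eq:psi} gives $y\in[k_i,k_j]$. The map $\pi$ is injective on the affine hull of $\R^3\times[k_i,k_j]$, so $(x,y)$ lies on the line through $e$. Now $X$ is contained in the product of $Q$ with the ball bounded by the sphere through the tips. Both endpoints of $e$ are extreme points of this convex set. Hence $(x,y)\in e$.

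Suppose next that $e$ joins $o$ and $(t,k_i)$. Then $x=\mu t$ and $\pi_0y=\mu\pi_0k_i$ for some real $\mu$. By Lemma~\ref{lem:base}(v), we have $0\le\mu\le1$, and every base simplex containing $x$ has height $\mu$ at $x$. Thus $y\in\mu Q$. Applying \eqref{eq:psi} with $j=i$ gives $y=\mu k_i$, so $(x,y)\in e$.
\end{proof}

\section{Packing copies of the gadget}\label{sec:packing}

\begin{definition}
A \emph{packing} is a finite family of invertible affine maps $\varphi_g$ of $\R^d$ such that, for $g\ne g'$, the set $\varphi_g(X)\cap\varphi_{g'}(X)$ is empty or is a common vertex or edge of $\varphi_g(L)$ and $\varphi_{g'}(L)$.
\end{definition}

For a packing we write $\bL=\bigcup_g\varphi_g(L)$ and $\tau_g=\varphi_g(\tau)$. Then $\bL$ is a simplicial complex, and it remains one when the triangles $\tau_g$ are added. None of these triangles belongs to $\bL$, but all their edges do.

\begin{proposition}\label{prop:packing}
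For every integer $r\ge1$ there is a packing with $r^{E_0}$ copies and $f_1(\bL)\le E_0\,r^{E_0-1}$.
\end{proposition}

\begin{proof}
The copies are indexed by the functions $g$ that assign a number $g_e\in\{1,\dots,r\}$ to each edge $e$ of $L$. For each edge choose an affine map $\lambda_e:\R^7\to\R^6$ with zero set $\ell_e$. Let
\[
V=\R^7\oplus\bigoplus_{e}\bigoplus_{i=1}^r\R^6 .
\]
Define an affine map $A_g:\R^7\to V$ as follows. The first component of $A_g(z)$ is $z$. Its component $(e,i)$ is $\lambda_e(z)$ if $i=g_e$, and is zero otherwise.

For fixed $g$ and $g'$, the vectors $A_g(z)-A_{g'}(z')$ form the image of an affine map from $\R^{14}$. They therefore span a subspace of dimension at most $15$. Since $d\ge15$, a generic linear map $P:V\to\R^d$ is injective on each of these finitely many subspaces. So there is $c>0$ such that
\begin{equation}\label{eq:lower}
|PA_g(z)-PA_{g'}(z')|\ \ge\ c\,\bigl(|z-z'|+|\lambda_e(z)|+|\lambda_e(z')|\bigr)
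\qquad\text{whenever }g_e\ne g'_e .
\end{equation}
Put
\[
\varphi_g(a)=PA_g(\pi a)+\varepsilon a .
\]
All these maps are invertible when $\varepsilon>0$ is sufficiently small. The restriction of $\varphi_g$ to an edge $e$ does not depend on $g_e$, because $\lambda_e$ vanishes on $\pi(e)$. Hence each edge of $L$ has at most $r^{E_0-1}$ different images.

It remains to show that this is a packing. We first claim that there is a constant $C$ such that
\begin{equation}\label{eq:upper}
|a-a'|\ \le\ C\bigl(|\pi a-\pi a'|+|\lambda_e(\pi a)|+|\lambda_e(\pi a')|\bigr)
\end{equation}
for all $a,a'\in X$ and all edges $e$. By Lemmas~\ref{lem:thin} and~\ref{lem:hoffman}, there are points $b,b'\in e$ with $|a-b|=O(|\lambda_e(\pi a)|)$ and $|a'-b'|=O(|\lambda_e(\pi a')|)$. The map $\pi$ is injective on the line through $e$, so $|b-b'|=O(|\pi b-\pi b'|)$. The triangle inequality now gives \eqref{eq:upper}. Neither $c$ nor $C$ depends on $\varepsilon$, and we take $\varepsilon<c/C$.

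Let $g\ne g'$, and suppose that $\varphi_g(a)=\varphi_{g'}(a')$ with $a,a'\in X$. Let $J$ be the set of edges $e$ with $g_e\neq g'_e$. For $e\in J$, inequalities \eqref{eq:lower} and \eqref{eq:upper} give
\[
\varepsilon|a-a'|=|PA_g(\pi a)-PA_{g'}(\pi a')|\ \ge\ \frac cC\,|a-a'| .
\]
Therefore $a=a'$. Then \eqref{eq:lower} gives $\lambda_e(\pi a)=0$, so $a\in e$ by Lemma~\ref{lem:thin}. Conversely, $\varphi_g$ and $\varphi_{g'}$ agree on $\bigcap_{e\in J}e$. We conclude that
\begin{equation}\label{eq:meet}
\varphi_g(X)\cap\varphi_{g'}(X)=\varphi_g\Bigl(\bigcap_{e\in J}e\Bigr)=\varphi_{g'}\Bigl(\bigcap_{e\in J}e\Bigr),
\end{equation}
which is empty, a vertex or an edge.
\end{proof}

\section{Lower bounds for \minmorse}\label{sec:results}

\subsection{One cohomology class for each copy}

\begin{proposition}\label{prop:classes}
Let $C$ be a $d$-dimensional complex, and identify one of its $d$-simplices with a simplex $\Delta\subset\R^d$. Consider a packing with $M$ copies whose bodies lie in the interior of $\Delta$. Let $K$ be a subdivision of $C$ that contains $\bL$ and all triangles $\tau_g$. Then every gradient $\cV$ on $K$ satisfies
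\[
m_2(\cV)\ \ge\ M-f_1(\bL).
\]
\end{proposition}

\begin{proof}
Let $\cL$ be the sign system of the walls of all copies together. It is constant near $\partial\Delta$, so it extends to $|K|\setminus|\bL|$. For each copy $g$ we construct a cocycle $\omega_g\in C^2(K,\bL;\cL)$ such that
\begin{equation}\label{eq:dual}
\omega_g(\tau_g)\neq0,\qquad\omega_g(\tau_{g'})=0\quad\text{for }g'\ne g .
\end{equation}
Every coboundary vanishes on each $\tau_{g'}$, since the edges of $\tau_{g'}$ lie in $\bL$. So \eqref{eq:dual} implies $\dim H^2(K,\bL;\cL)\ge M$, and Lemma~\ref{lem:morse} finishes the proof.

Fix $g$ and use the coordinates of this copy, so that its apex is $o$. Let $U$ be a small open ball around $o$. We require that $U$ lies in the interior of $\Delta$ and in the open star of $o$, and that it misses the walls of the caps of this copy. Inside $U$, the frame of the copy is the union of the boundaries of its six blade walls. The edges of the copy that meet $U$ lie over spokes.

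\paragraph{Step 1: Coloring the walls.}
Let $Y$ consist of $o$ and the points $(x,y)$ of the six blade walls for which $x$ has position at most $3/4$ in the corresponding blade. By Lemma~\ref{lem:base}(v), the set $(Y\cap U)\setminus\{o\}$ meets no edge of this copy. By the definition of a packing, it therefore meets no other body.

Give the part of a blade wall of type $i$ with position less than $3/4$ the color $2^i\in\F$. This is well defined for $i$ modulo $3$, since $2^3=1$ in $\F$. All other parts of walls, including all walls of other copies, get the color $0$. Label a stratum of color $\gamma$ with the involution $r_\gamma(a)=2\gamma-a$.

We check the condition of Section~\ref{sec:walls} on $W=U\setminus|\bL|$. Around a stratum outside $Y$, a small loop meets an even number of walls, all of color $0$. At a point of $Y\cap W$ there are two possibilities. The point may be interior to a single wall whose color is constant nearby, and then there is nothing to check. Otherwise a host wall and a guest wall cross there. By Lemma~\ref{lem:base}(i), the host has a constant color $\gamma$ near the point, while the guest has color $2\gamma$ on one side of the host and color $0$ on the other. The required relation is
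\[
r_0\,r_\gamma\,r_{2\gamma}\,r_\gamma=\mathrm{id},
\]
and it holds: $a\mapsto2\gamma-a\mapsto2\gamma+a\mapsto-a\mapsto a$.

We obtain a locally constant sheaf $\cA$ on $W$. Every $r_\gamma$ has linear part $-1$, so the difference of two local sections of $\cA$ is a local section of $\cL$. The constant $0$ is a section of $\cA$ on $W\setminus Y$.

\paragraph{Step 2: Sections along the frame.}
For each point $z\neq o$ of $|\bL|\cap U$ we define a section $s_z$ of $\cA$ on the part of $W$ near $z$.

If $z\notin Y$, let $s_z=0$.

If $z\in Y$, then $z=(x,y)$ lies on the boundary of a blade wall $\sigma\otimes Q$ of our copy. The position of $x$ in $\sigma$ is at most $3/4$, because blades cross only at positions $2/9$ and $3/4$. In particular $y\in h_\sigma(x)\partial Q$. Let $i$ be the type of $\sigma$. There are two cases.
\begin{itemize}
\item The position is less than $3/4$. Then no other wall passes through $z$. Indeed, another blade can contain $x$ only as a guest of $\sigma$, and its height at $x$ is then strictly smaller. Let $s_z$ be the constant $2^i$. This is a section because $r_{2^i}$ fixes $2^i$.
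\item The position equals $3/4$. Then $z$ is an interior point of the wall of the host, which has color $2^{i-1}$ and cuts a neighborhood of $z$ in two. Let $s_z$ be $2^i$ on the side that contains the colored part of the wall of $\sigma$, and $0$ on the other side. This is a section because $r_{2^{i-1}}$ exchanges $0$ and $2^i$, while $r_{2^i}$ fixes $2^i$ and $r_0$ fixes $0$.
\end{itemize}
These definitions are locally consistent: if $z'\in|\bL|$ is close enough to $z$, then $s_{z'}=s_z$ near $z'$.

\paragraph{Step 3: The cocycle.}
For each edge $oa$ of $K$, choose a point $z_a\in U$ in its interior. If $oa\in\bL$, take the section $s_{z_a}$ from Step~2. Otherwise take any section of $\cA$ near $z_a$. For every simplex $\sigma\notin\bL$ that contains $oa$, the chosen section extends uniquely over the convex set $U\cap\operatorname{relint}\sigma$. We denote the extension by $s_a$. These extensions are compatible with passing from $\sigma$ to a coface.

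For an oriented triangle $oab\notin\bL$, put
\[
\omega_g(oab)=s_b-s_a\in\cL_{oab}.
\]
Let $\omega_g$ vanish on all triangles that do not contain $o$.

The coboundary of $\omega_g$ clearly vanishes on tetrahedra that do not contain $o$. Consider a tetrahedron $oabc\notin\bL$. Over its interior we have
\[
(s_b-s_a)+(s_c-s_b)+(s_a-s_c)=0 .
\]
If the triangle $oab$ is not in $\bL$, the first term is its contribution to the coboundary. If $oab\in\bL$, the first term is zero, by local consistency along the segment from $z_a$ to $z_b$. The same applies to the other two terms. Hence $\delta\omega_g=0$.

\paragraph{Step 4: Values on the test triangles.}
Let $g'\ne g$. If $o\notin\tau_{g'}$, then $\omega_g(\tau_{g'})=0$ by definition. Otherwise $(\tau_{g'}\cap U)\setminus\{o\}$ is disjoint from $Y$. Both edges of $\tau_{g'}$ at $o$ belong to $\bL$, so both sections in the definition of $\omega_g(\tau_{g'})$ are the constant $0$. Again the value is zero.

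The two edges of $\tau_g$ at $o$ also belong to $\bL$, and they carry the section $0$. The interior of $\tau_g$ meets no other body. By Lemma~\ref{lem:base}(ii), a path across $\tau_g\cap U$ from one edge to the other crosses exactly one wall. It does so at an interior point of that wall, in a part of color $2^2=4$. Thus the first section arrives at the second edge with the value $r_4(0)=8\neq0$. So $\omega_g(\tau_g)\ne0$, and \eqref{eq:dual} is proved.
\end{proof}

\subsection{Non-collapsible subdivisions}

\begin{theorem}\label{thm:main}
For every $d\ge15$, the $d$-simplex has a linear subdivision that is not collapsible. Consequently, the conjectures of Lickorish and Goodrick are false, and Hudson's problem has a negative answer.
\end{theorem}

\begin{proof}
Take the packing of Proposition~\ref{prop:packing} with $r=E_0+1$. Then
\[
M-f_1(\bL)\ \ge\ r^{E_0-1}(r-E_0)\ \ge\ 1 .
\]
Choose a $d$-simplex $\Delta$ that contains all bodies in its interior. By Lemma~\ref{lem:extend}, it has a subdivision $T$ that contains $\bL$, all triangles $\tau_g$, and $\partial\Delta$. By Proposition~\ref{prop:classes}, every gradient on $T$ has a critical triangle. So $T$ is not collapsible.
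\end{proof}

\begin{theorem}\label{thm:linear}
For every $d\ge15$ there is a constant $c_d>0$ with the following property. Every $d$-dimensional simplicial complex has linear subdivisions with arbitrarily many simplices $N$ on which every gradient has at least $c_dN$ critical triangles.
\end{theorem}

\begin{proof}
Let $C$ have $n_C$ simplices, and let the complex $T$ from the previous proof have $n_T$ simplices. By repeatedly starring $d$-simplices at interior points, split one $d$-simplex of $C$ into $k\ge n_C$ simplices of dimension $d$. Replace each of these by an affine copy of $T$. The copies fit together, because $T$ does not subdivide its boundary. The result is a subdivision of $C$ with $k\le N\le n_C+kn_T\le 2kn_T$ simplices.

The $k$ packings lie in disjoint open sets, so their union is a packing. It satisfies $M-f_1(\bL)\ge k$. Proposition~\ref{prop:classes} gives at least $k\ge N/(2n_T)$ critical triangles.
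\end{proof}

\begin{remark}
Apply Theorem~\ref{thm:linear} to a simplex. By~\cite{AB}, one barycentric subdivision then lowers the optimum of \minmorse\ from $\Omega(N)$ to $1$. This is consistent with Proposition~\ref{prop:classes}. The subdivision creates new edges inside the higher-dimensional faces of $\bL$, and these edges are not shared between copies.
\end{remark}

\subsection{Complete fans}

A complete simplicial fan in $\R^d$ is the cone over a simplicial $(d-1)$-sphere, and it is called shellable if this sphere is shellable.

\begin{corollary}\label{cor:fan}
For every $d\ge15$ there is a complete simplicial fan in $\R^d$ whose sphere has a critical edge in every gradient. In particular, this fan is not shellable.
\end{corollary}

\begin{proof}
Let $T$ be the complex from Theorem~\ref{thm:main}, and let $v=\varphi_g(o)$ be the apex of a copy. The simplices of $T$ at $v$ span a complete simplicial fan, whose sphere is the link $S$ of $v$. Let $S'$ be the link of $v$ in $\bL$, and let $D<r$ be the number of edges of $L$ at $o$.

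By \eqref{eq:meet}, the copies that contain $v$ are those whose index agrees with $g$ on all edges not containing $o$. There are $r^D$ of them, and $f_0(S')\le Dr^{D-1}$.

Transfer $\cL$ to $|S|\setminus|S'|$ by shrinking $S$ towards $v$. The cochains of $(T,\bL)$ supported on simplices that contain $v$ are then the cochains of $(S,S')$, with the degree lowered by one. So the cocycles of these $r^D$ copies become $1$-cocycles of $(S,S')$. They are independent in cohomology by \eqref{eq:dual}, since each test triangle becomes an edge with both endpoints in $S'$. By Lemma~\ref{lem:morse}, every gradient on $S$ has at least $r^{D-1}(r-D)>0$ critical edges. On the other hand, a shellable sphere has a gradient whose only critical simplices are a vertex and a top-dimensional simplex~\cite{Chari}.
\end{proof}

\section{Conclusion and Discussion}

We have shown that convexity does not guarantee a good Morse matching. In every dimension $d\ge15$, the optimum on a subdivided simplex can be linear in the size of the input. We close with three questions that the construction leaves open.

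\paragraph{The remaining dimensions.}
Lickorish's conjecture holds for $d\le3$, and our argument says nothing about $4\le d\le14$. The bound $15=2\cdot7+1$ comes from putting two copies of $\R^7$ in general position. Three of the seven coordinates carry the building block, and four expose the edges of $Q$. We have not tried to optimize it. Dimension $4$ seems to need another idea, since our packing has many more triangles than edges.

\paragraph{Smaller examples.}
For $d=15$ the gadget has only $157$ vertices, but the packing uses $(E_0+1)^{E_0}$ copies. The counterexample is therefore enormous, and $c_d$ is tiny. Any packing with more copies than edges would do, and a more economical one would give a smaller example.

\paragraph{Complexity on convex inputs.}
Had the conjecture been true, deciding collapsibility of a subdivided simplex would have been trivial. It now makes sense to ask whether this problem is NP-hard, and whether the inapproximability results of~\cite{BR19,BR25} persist on convex complexes. Proposition~\ref{prop:classes} supplies lower bounds for such a reduction. Matching upper bounds would require control over the triangulation outside the gadgets.

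\appendix

\section{Structural properties of the building block}\label{app:base}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
The six blades lie in the six distinct planes
\begin{equation}\label{eq:planes}
3x_2=\pm2x_3\ \ (\text{type 1}),\qquad 2x_1=\pm3x_3\ \ (\text{type 2}),\qquad 3x_1=\pm2x_2\ \ (\text{type 3}).
\end{equation}
Let $B=\conv\{0,p,p'\}$. The group $G$ acts transitively on the twelve pairs consisting of a blade of type $i$ and a blade of type $i+1$. One such pair is $(B,\alpha B)$. Each shield $\gamma\Theta$ belongs to the blade $\gamma B$, and we give it the same type.

(i) Two blades of the same type $i$ have $x_i=w$ and $x_i=-w$ respectively, so they meet only at the origin. For the pair $(B,\alpha B)$ we solve
\[
(2u,3u,w)=(w',2u',3u').
\]
The solutions with $w\ge0$ are the nonnegative multiples of $u=2$, $w=9$, $u'=3$, $w'=4$. So the positions are $2/9$ and $3/4$, and the heights are in the ratio $9:4$. The element of $G$ that negates $x_2$ and $x_3$ preserves $\alpha B$, changes the sign of $u'$, and moves $B$ to the other blade of type $3$. This gives the crossing on the second ray of position $3/4$.

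(ii) An interior point of the probe has the form
\[
\mu p+\nu q=(2\mu+\nu,\ 3\mu+2\nu,\ \mu+3\nu),\qquad\mu,\nu>0,
\]
and has height $\mu+\nu$. Its coordinates are positive, so only the three planes in \eqref{eq:planes} with the plus sign matter. The equation $3x_2=2x_3$ gives $\mu=0$, and $3x_1=2x_2$ gives $\nu=0$. The equation $2x_1=3x_3$ gives $\mu=7\nu$, that is, the point $\nu(15,23,10)$. On the blade $(3u,w,2u)$ this point has $u=5\nu$ and $w=23\nu$. Its height on the probe is $8\nu$.

(iii) Two shields of the same type $i$ lie in the half-spaces $x_i\ge1$ and $x_i\le-1$. For shields of different types it suffices to consider $\Theta$ and $\alpha\Theta$, which share the vertex $q$. The function $25x_1-12x_2+7x_3$ has the value $22$ at $q$. At the other vertices $p,p',q'$ of $\Theta$ its values are $21,-7,20$. At the other vertices $(1,-2,-3)$, $(3,1,2)$, $(3,-1,-2)$ of $\alpha\Theta$ its values are $28,77,73$. So the two shields meet only in $q$.

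(iv) Among the tips, $x_3$ is maximal exactly at $q$ and $q'$. The function $x_1+x_2+x_3$ is maximal exactly at the three non-collinear points $p$, $q$ and $(3,1,2)$. Hence $[q,q']$ and $[p,q]$ are edges of the convex hull, and so is $[p',q']=\beta[p,q]$.

(v) It suffices to check the blades, the shields and the probe.

For the blades we may assume $t=p$. This point lies in exactly one of the planes \eqref{eq:planes}, namely that of $B$, and $\R p\cap B=[0,p]$.

For the shields we may assume that the shield is
\[
\Theta=\Bigl\{x:\ |2x_1-x_2|\le\tfrac{3-x_3}2,\quad|2x_2-3x_1|\le\tfrac{x_3-1}2\Bigr\}.
\]
Put $m(x)=|2x_1-x_2|+|2x_2-3x_1|$. On $\Theta$ we have $m(x)\le1\le x_3\le3$. Up to $\beta$, the twelve lines through tips are spanned by
\[
(2,3,1),\quad(1,2,3),\quad(3,1,2),\quad(2,-3,1),\quad(1,-2,3),\quad(3,-1,2).
\]
For the last four vectors, $m$ equals $12,19,11,18$. In each case this exceeds $x_3$, so these lines miss $\Theta$. For $\mu p\in\Theta$, the inequalities $m\le1\le x_3$ force $\mu=1$. For $\mu q\in\Theta$, the inequalities $\mu\le(3\mu-1)/2$ and $3\mu\le3$ force $\mu=1$. So the line through a tip $t$ meets a shield at most in $t$, and only when $t$ is a vertex of the shield.

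Finally, a nonzero point of the probe has positive coordinates and satisfies $7x_1-5x_2+x_3=0$. The product of the coordinates of a tip is $6$, so no tip has three negative coordinates. The tips with positive coordinates are $p$, $q$ and $(3,1,2)$, and the last one does not satisfy the equation. The lines $\R p$ and $\R q$ meet the probe in its two spokes.
\end{proof}

\end{document}
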